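\documentclass[a4paper,11pt]{article}

\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\title{Frobenius descent and lifting to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newenvironment{xmps}[1][Examples]{\begin{trivlist} \item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newenvironment{rmk}[1][Remark]{\begin{trivlist} \item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newenvironment{rmks}[1][Remarks]{\begin{trivlist} \item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\newcommand{\dd}{\mathrm d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\oA}{\overline A}
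\newcommand{\RG}{\mathrm R\Gamma}

\begin{document}

\maketitle

\begin{abstract}
We give a criterion, stated entirely in characteristic $p>2$, for a smooth proper variety to lift formally to characteristic zero.
When the tangent bundle is simple, a lifting exists if and only if the de Rham algebra has a deformation over $k[[u]]$ on which frobenius is an isogeny.
The general case reduces to this one by blowing up finitely many points.
From any such deformation we construct a prism and a lifting over it, and we show that the deformation generically computes the mod $p$ \'etale cohomology of that lifting.
This is a converse to Frobenius descent for $q$-de Rham and prismatic cohomology.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

It has been known since Serre \cite{Serre} that a smooth proper variety $X$ over an algebraically closed field $k$ of characteristic $p$ need not come from characteristic zero.
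Deligne and Illusie \cite{DI} discovered that the first step of the lifting problem can be decided without leaving characteristic $p$: the variety lifts modulo $p^2$ exactly when the truncation $\tau_{\leq 1}$ of its de Rham complex decomposes.
We give here a criterion of the same nature for lifting all the way to characteristic zero, with arbitrary ramification.

The criterion is suggested by the $q$-deformation of differential calculus \cite{Scholze}.
On the multiplicative group, the twisted de Rham complex of level $-1$ of Gros, Le Stum and Quir\'os \cite{GLQ} is given by
\begin{equation} \label{qdr}
x^n \mapsto \frac{q^{pn}-1}{q-1}\, x^n \, \frac{\dd x}{x}.
\end{equation}
Modulo $p$, this is a complex over $k[[u]]$ with $u=q-1$.
They prove, in dimension one, that frobenius identifies twisted calculus of level $-1$ with twisted calculus of level $0$, and they relate this Frobenius descent to prismatic crystals (see \cite{MT} and \cite{Li} for higher dimension and \cite{Bhatt} for recent developments).
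The cohomological form of Frobenius descent is the theorem of Bhatt and Scholze \cite{BS} that frobenius is an isogeny on prismatic cohomology.
A lifting of $X$ therefore leaves a trace in characteristic $p$: the de Rham algebra of $X$ deforms over $k[[u]]$ in such a way that frobenius becomes bijective once $u$ is inverted.

In all these works, a prism and a variety over it are given from the start.
We show that both can be produced from the deformation.
Assume that $p$ is odd and that the tangent bundle of $X$ has only scalar endomorphisms.
Let $K$ be a presheaf of flat cosimplicial $k[[u]]$-algebras on $X$ such that $H^*(K/u) \simeq \Omega^*_X$.
Our main result (theorems \ref{mainthm} and \ref{compar}) is the following:
\emph{if frobenius is an isogeny on $K$, then $K$ determines a perfectoid field $E$ of characteristic zero and a smooth formal lifting $\cX$ of $X$ over $\cO_E$, and there is an isomorphism
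\[
\RG(X,K) \otimes_{k[[u]]} C^\flat \simeq \RG_{\mathrm{\acute et}}(\cX_C, \mathbb F_p) \otimes_{\mathbb F_p} C^\flat,
\]
where $C$ is a completed algebraic closure of $E$.}
Consequently (theorem \ref{criterion}), \emph{$X$ lifts formally to characteristic zero if and only if such a $K$ exists}.
An arbitrary smooth proper variety acquires a simple tangent bundle after finitely many points have been blown up, and this does not affect liftability.
We thus obtain a criterion for all smooth proper varieties (corollary \ref{general}).
In particular, the need for a lifting in the construction of $q$-de Rham cohomology cannot be avoided by reducing the coefficients modulo $p$, or by giving up functoriality.

There are earlier results that recover a $p$-adic cohomology theory, or its base, from formal properties.
Mondal \cite{Mondal} showed that crystalline cohomology is the only functorial deformation of de Rham cohomology, and Lahoti and Manam \cite{LM} described the syntomification inside the moduli of ring stacks.
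These statements concern a theory defined on all varieties at once, and they rest on the ring structure of the affine line.
Holeman \cite{Holeman} characterized the prismatic cohomology of a given scheme over a given prism as a derived $\delta$-ring.
Here there is a single variety, no $\delta$-structure and no ring in which $p \neq 0$.
The closest model for our result is a theorem of Wintenberger \cite{Win}: a wild automorphism of infinite order of $k((u))$, with ramification numbers $i_n$, comes through the field of norms from a local field of characteristic zero exactly when $i_n/p^n$ is bounded.
We attach similar numbers $t_n$ to $K$, and the lifting exists as soon as $t_n/p^n$ is bounded.
Our tools are the d\'ecalage functor, used as in \cite{BMS}, and successive approximation with a bounded loss, in the manner of Tate \cite{Tate}.

The article is organized as follows.
In section \ref{defo}, we define deformations of the de Rham algebra and recall why a lifting provides one.
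In section \ref{ramif}, we introduce the numbers $t_n$.
In section \ref{perf}, we pass to the perfection of $K$ and show that its first cohomology group is described, up to a bounded error, by the Bockstein map of Witt vectors of length two.
Section \ref{lift} contains the construction of $E$ and $\cX$, which are found together: at each step, the obstruction to lifting the functions of $X$ is a scalar, and we cancel it by changing $E$.
In section \ref{prism}, we compare $K$ with the prismatic cohomology of $\cX$.
The criterion is deduced in section \ref{crit}.

\section{Deformations of the de Rham algebra} \label{defo}

We fix an odd prime $p$ and an algebraically closed field $k$ of characteristic $p$.
We set $S := k[[u]]$ and denote its frobenius by $\phi$.
We let $X$ be a connected smooth proper $k$-scheme of dimension $d \geq 1$, and we call $X$ \emph{simple} if $\mathrm{End}(\Omega^1_X) = k$.
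An affine open subset $U$ is \emph{small} if it has \emph{coordinates}, that is, functions whose differentials form a basis of $\Omega^1_U$.

Rings are commutative.
A cosimplicial ring will be identified with its cochain complex, which is a differential graded algebra for the cup product.
Its differential is denoted by $\partial$, and we keep $\dd$ for the de Rham differential.

\begin{dfn}
A \emph{deformation of the de Rham algebra} of $X$ is a presheaf $K$ of $u$-torsion free cosimplicial $S$-algebras on the affine open subsets of $X$, together with an isomorphism of presheaves of graded $k$-algebras
\[
H^*(K/u) \simeq \Omega^*_X.
\]
We say that \emph{frobenius is an isogeny} on $K$ if, on every affine open subset, each cohomology module of the cone of
\[
F : K' := S \otimes_{\phi, S} K \to K, \quad \lambda \otimes x \mapsto \lambda x^p
\]
is killed by a power of $u$.
\end{dfn}

The terminology comes from the Cartier isomorphism, which identifies the cohomology of the de Rham algebra with $\Omega^*_X$ up to a frobenius twist of $k$.
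This is the only property of $K/u$ that we need.

We will use the d\'ecalage of a complex $N$ of $f$-torsion free modules in non-negative degrees:
\[
(\eta_f N)^i := \{x \in f^iN^i : \partial x \in f^{i+1}N^{i+1}\}.
\]
This is a subalgebra if $N$ is a differential graded algebra.
We have $\eta_f\eta_g = \eta_{fg}$, and $N^i/(\eta_fN)^i$ is killed by $f^{i+1}$.
By lemma 6.4 and proposition 6.12 of \cite{BMS}, the map $x \mapsto x/f^i$ induces isomorphisms
\begin{equation} \label{decal}
H^i(\eta_fN) \simeq H^i(N)/H^i(N)[f] \quad \mathrm{and} \quad H^i(\eta_fN/f) \simeq H^i\bigl(H^*(N/f), \beta\bigr),
\end{equation}
where $\beta$ is the Bockstein map.
They are compatible with products.
It also follows from the definition that, if $N$ has no $h$-torsion, then $H^0(\eta_fN/h)$ injects into $N^0/h$ and
\begin{equation} \label{hzero}
H^0(\eta_fN/h) = \{x \bmod h : x \in N^0,\ \partial x \in hfN^1\}.
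\end{equation}

We say that $X$ \emph{lifts to characteristic zero} if it is the special fiber of a smooth formal scheme over the ring of integers $\cO$ of a finite extension of $W(k)[1/p]$.
One direction of our criterion is contained in the work of Bhatt and Scholze:

\begin{prop} \label{easy}
If $X$ lifts to characteristic zero, then its de Rham algebra has a deformation on which frobenius is an isogeny.
\end{prop}

\begin{proof}
Write $\cO = W(k)[[u]]/(P)$ with $P$ an Eisenstein polynomial, and consider the Breuil--Kisin prism $(W(k)[[u]], (P))$, with $\phi(u) = u^p$.
The prismatic cohomology $\Delta$ of an affine open subset $\mathcal U$ of the lifting is computed by a \v Cech--Alexander complex.
This is a flat cosimplicial $\delta$-algebra over $W(k)[[u]]$, and it may be chosen functorially (\cite{BS}, section 4.3).
Let $K$ be its reduction modulo $p$.
By the Hodge--Tate comparison (\cite{BS}, theorem 6.3), we have $H^*(\Delta/P) \simeq \Omega^*_{\mathcal U/\cO}$.
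These modules are flat over $\cO$, so that $H^*(K/u) \simeq \Omega^*_X$.
By theorem 15.3 of \cite{BS}, frobenius identifies $\phi^*\Delta$ with $\eta_P\Delta$ in the derived category.
Each cohomology module of its cone is therefore killed by a power of $P$.
This remains true modulo $p$, where $P$ becomes a power of $u$.
\end{proof}

\section{Ramification numbers} \label{ramif}

From now on and until the end of section \ref{prism}, we assume that $X$ is simple and we fix a deformation $K$ of its de Rham algebra.

For $N \geq 1$, we let $Z_N \subset \cO_X = H^0(K/u)$ be the presheaf of those functions that have a representative $x \in K^0$ with $\partial x \in u^NK^1$.
For $e \geq 0$, we set
\[
E_e := H^*(\eta_{u^e}K/u)
\]
and we denote its Bockstein derivation by $\beta_e$.
By \eqref{decal} and \eqref{hzero}, we have $E_{e+1} = H^*(E_e, \beta_e)$ and $E^0_e = Z_{e+1}$.
We write $\cO_X^{p^n}$ for the ring of $p^n$th powers and $\Omega^*_{(n)}$ for its algebra of differential forms over $k$.

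\begin{dfn}
The \emph{ramification numbers} of $K$ are $t_{-1} := 0$ and
\[
t_n := \sup \{N : \cO_X^{p^n} \subset Z_N\} \in \mathbb Z_{\geq 1} \cup \{\infty\} \quad (n \geq 0).
\]
\end{dfn}

Since $\partial(x^p) = (\partial x)^p$ in the ring $K^1$, we have $t_{n+1} \geq pt_n$.
We may therefore define the \emph{ramification rate}
\[
r(K) := \lim t_n/p^n = \sup t_n/p^n \in [1, \infty].
\]

\begin{xmps}
\begin{enumerate}
\item For a constant deformation, we have $t_0 = \infty$.
\item For the complex \eqref{qdr} modulo $p$, the same definition gives $t_n = p^{n+1}-1$, and the rate is $p$.
\end{enumerate}
\end{xmps}

\begin{prop} \label{pages}
Assume $t_n < \infty$.
Then $E_e \simeq \Omega^*_{(n)}$ for $t_{n-1} \leq e < t_n$.
In this range, $\beta_e = 0$, except that $\beta_{t_n-1} = c_n\dd$ with $c_n \in k^\times$.
Moreover, $E_{t_n} \simeq \Omega^*_{(n+1)}$ through the Cartier isomorphism.
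\end{prop}

\begin{proof}
By induction, we may assume that $E_{t_{n-1}} = \Omega^*_{(n)}$.
By definition of $t_n$, the map $\beta_e$ vanishes in degree $0$ for $t_{n-1} \leq e < t_n-1$ and does not for $e = t_n-1$.
For $t_{n-1} \leq e < t_n$, the $E^1_e$ thus form a decreasing sequence of $\cO_X^{p^n}$-submodules of $\Omega^1_{(n)}$.
The map
\[
\beta_{t_n-1} : \cO_X^{p^n} \to E^1_{t_n-1} \subset \Omega^1_{(n)}
\]
is a non-zero $k$-linear derivation.
Since $X$ is simple, so are its frobenius twists, and this derivation is $c_n\dd$ for some $c_n \in k^\times$.
Its image generates $\Omega^1_{(n)}$, so that $E^1_{t_n-1} = \Omega^1_{(n)}$.
Hence the earlier $\beta_e$ vanish in degree $1$ also.
As $\Omega^*_{(n)}$ is generated in degrees $0$ and $1$, we see by induction on $e$ that they vanish in all degrees.
Finally, $\beta_{t_n-1}$ is a derivation of square zero which equals $c_n\dd$ on functions, and therefore everywhere.
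\end{proof}

\begin{prop} \label{rate}
If frobenius is an isogeny on $K$, then $r(K) < \infty$.
\end{prop}

\begin{proof}
We work on one non-empty affine open subset.
Let $u^c$ kill $H^0$ and $H^1$ of the cone of $F$.
Then $u^{2c}$ kills the cokernel of $H^0(K'/u^N) \to H^0(K/u^N)$ for all $N$.
We claim that
\begin{equation} \label{incl}
Z_{pM+2c} \subset Z_M^p \quad \text{for all } M \geq 1.
\end{equation}
Let $N := pM+2c$ and let $x \in K^0$ satisfy $\partial x \equiv 0 \bmod u^N$.
We can write $u^{2c}x \equiv F(y) \bmod u^N$ with $\partial y \equiv 0 \bmod u^N$.
The map $H^0(K'/u) \to H^0(K/u)$ is the relative frobenius of $\cO_X$, which is injective.
Using this $2c$ times, we find that $y = u^{2c}y'$ with $x \equiv F(y')$ and $\partial y' \equiv 0$ modulo $u^{pM}$.
Write $y' = \sum_{i=0}^{p-1} u^i \otimes y_i$.
Then $\partial y_0 \equiv 0 \bmod u^M$ and $x \equiv y_0^p \bmod u$, which proves \eqref{incl}.

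If $t_{n-1}$ is finite and $M := t_{n-1}+1$, then $Z_M = \cO_X^{p^n}$ by proposition \ref{pages}.
Thus \eqref{incl} gives $t_n < p(t_{n-1}+1)+2c$.
It follows that all $t_n$ are finite and that $t_n/p^n$ is bounded.
\end{proof}

We assume from now on that $r := r(K)$ is finite, and we set
\[
\Lambda_n := \eta_{u^{t_{n-1}}}K.
\]
Statements about presheaves are meant for their sections on a small open subset $U$.

\begin{lem} \label{free}
If $1 \leq j \leq t_n - t_{n-1}$, then $H^*(\Lambda_n/u^j)$ is free over $S/u^j$ and its formation commutes with any base change.
\end{lem}

\begin{proof}
By proposition \ref{pages}, the first $j-1$ differentials of the Bockstein spectral sequence of $\Lambda_n$ vanish.
The elements of a $k$-basis of $H^*(\Lambda_n/u)$ can therefore be lifted to cocycles modulo $u^j$.
This defines a map to $\Lambda_n/u^j$ from a graded free $S/u^j$-module with zero differential.
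It is a map between complexes of flat modules and a quasi-isomorphism modulo $u$.
By d\'evissage, it is a quasi-isomorphism after tensoring with any $S/u^j$-module.
\end{proof}

We will need explicit generators.
If $x \in K^0$ has images $x_{(0)}, x_{(1)}$ in $K^1$, so that $\partial x = x_{(1)} - x_{(0)}$, we set
\[
\gamma(x) := \frac{x_{(1)}^p - x_{(0)}^p - (x_{(1)}-x_{(0)})^p}{p} \in K^1,
\]
the right hand side being a polynomial with integer coefficients.
In Witt vectors of length two, we have
\begin{equation} \label{carry}
\partial [x] = [\partial x] + (0, \gamma(x)).
\end{equation}

\begin{lem} \label{basis}
Let $n \geq 1$ and $t := t_{n-1}$.
Let $z_1, \ldots, z_d$ be coordinates on $U$, and let $x_i \in K^0$ be a representative of $z_i^{p^{n-1}}$ with $\partial x_i \in u^tK^1$.
Then $\gamma(x_i)$ belongs to $\Lambda_n^1$ and is a cocycle of $\Lambda_n/u^t$.
The products $\gamma(x_{i_1}) \cdots \gamma(x_{i_m})$ with $i_1 < \cdots < i_m$ form a basis of $H^*(\Lambda_n/u^t)$ over $H^0(\Lambda_n/u^t)$.
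\end{lem}

\begin{proof}
Let $x$ be one of the $x_i$.
We have
\begin{equation} \label{lead}
\gamma(x) \equiv x_{(0)}^{p-1}\partial x \mod u^{2t}K^1.
\end{equation}
If $h, h' \in u^tK^2$ are the successive differences of the three images of $x$ in $K^2$, then
\[
\partial\gamma(x) = \frac{(h+h')^p - h^p - h'^p}{p} \in u^{pt}K^2 \subset u^{3t}K^2.
\]
This proves the first assertion.

The elements $\gamma(x)/u$ and $x_{(0)}^{p-1}\partial x/u$ are cocycles of $\eta_{u^{t-1}}K$ modulo $u$.
By \eqref{lead}, their difference lies in $u^tK^1$, and therefore in $u\,\eta_{u^{t-1}}K$.
Writing $\bar x$ for $x$ modulo $u$, we see that the class of $\gamma(x)$ in $E_t = H^*(\Omega^*_{(n-1)}, c_{n-1}\dd)$ is that of
\[
\bar x^{p-1}\beta_{t-1}(\bar x) = c_{n-1}\bar x^{p-1}\dd \bar x.
\]
By Cartier's theorem, our products form a basis of $E_t = H^*(\Lambda_n/u)$ over $E^0_t$.
Since $t \leq t_n - t_{n-1}$, we conclude with lemma \ref{free}: a map of free $S/u^t$-modules is bijective if it is so modulo $u$.
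\end{proof}

\section{Perfection and Witt vectors of length two} \label{perf}

We let $V$ be the completed perfection of $S$.
This is a valuation ring with maximal ideal $\mathfrak m$ and residue field $k$.
We set $K_n := V \otimes_S K$, where $S$ maps to $V$ by $\lambda \mapsto \lambda^{1/p^n}$.
The maps $a \otimes x \mapsto a \otimes x^p$ turn the $K_n$ into an inductive system of cosimplicial $V$-algebras.
Its limit $K_\infty$ is the perfection of $K_0$, and we denote by $R$ the $u$-adic completion of $K_\infty$.
Each $R^i$ is a perfect, complete and torsion free $V$-algebra.

We now fix some constants.
We set
\[
b := 1 + 1/p
\]
and we choose a power $s \leq p^{-2}$ of $p$.
In section \ref{prism}, we will require $s$ to be small in terms of $p$ and $d$ only.
We choose $\mu := u^c$ with $c \in \mathbb Z[1/p]$ and $(1-s)c < r/p \leq c$, and we normalize the valuation $v$ of $V$ by $v(\mu) = 1$.
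In example \eqref{qdr}, one would take $\mu = q-1$.
For $a \geq 0$ in $\mathbb Z[1/p]$, we write $\pi^a := [\mu^a] \in W(V)$.

Finally, we set $f_n := u^{t_{n-1}/p^n} \in V$ and
\[
L_n := V \otimes_S \Lambda_n = \eta_{f_n}K_n \subset K_n.
\]
Note that $u^{t_n} \in S$ acts on $K_n$ as $f_{n+1}^p$.
For $n$ large enough, \emph{which we always assume}, we have
\begin{equation} \label{sizes}
1-s \leq v(f_n) \leq 1 \quad \mathrm{and} \quad b+1 \leq p-ps \leq v(f_{n+1}^p) \leq p.
\end{equation}
The inequality $b+1 \leq p-ps$ holds because $p$ is odd.

By \eqref{sizes}, $\mu^b$ divides $f_{n+1}^p/f_n$.
Lemma \ref{free} then shows that
\[
\oA_n := H^0(L_n/\mu^b) \subset K_n^0/\mu^b
\]
is obtained by base change from a flat lifting of $\cO_X^{p^n}$ to an artinian quotient of $S$.
It is therefore a smooth $V/\mu^b$-algebra.
The same lemma shows that $\oA_n/h = H^0(L_n/h)$ when $h$ divides $\mu^b$, and that
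\begin{equation} \label{goodrep}
\text{any element of $\oA_n$ has a representative $x \in K_n^0$ with $\partial x \in f_{n+1}^pK_n^1$.}
\end{equation}
It follows from \eqref{hzero}, \eqref{sizes} and \eqref{goodrep} that the transition map sends $\oA_n$ into $\oA_{n+1}$.
Modulo $\mathfrak m$, this map is the $p$th power bijection $\cO_X^{p^n} \to \cO_X^{p^{n+1}}$.
Since both algebras are smooth and $\mathfrak m/\mu^b$ is a nil ideal, it is an isomorphism.
We denote the common value by
\[
\oA \subset H^0(R/\mu^b).
\]
When $U$ varies, the rings $\oA$ define a smooth proper scheme $\overline X$ over $V/\mu^b$ with special fiber $X$.
We write $\overline\Omega^i$ for its modules of differential forms.

\begin{lem} \label{scalar}
Any endomorphism of the sheaf $\overline\Omega^1/\mu^{1/p}$ is multiplication by an element of $V$.
\end{lem}

\begin{proof}
The cohomology of the endomorphism bundle is computed by a minimal complex of finite free $V/\mu^{1/p}$-modules in non-negative degrees.
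Its term of degree $0$ has rank one because $X$ is simple.
The identity is a cocycle which is non-zero modulo $\mathfrak m$, and it therefore generates this term.
\end{proof}

Let $W_2$ denote Witt vectors of length two.
The map $a \otimes x \mapsto (0, a^p \otimes x)$ identifies $K_{n+1}$ with the kernel of $W_2(K_n) \to K_n$, as a $K_n$-module.
Since $K_n$ is torsion free, we obtain square zero extensions of cosimplicial $W(V)$-algebras
\[
0 \to K_{n+1}/\mu^b \to W_2(K_n)/\pi^b \to K_n/\mu^b \to 0,
\]
which are compatible when $n$ varies.
The connecting map is a $V$-linear derivation on $\oA \subset H^0(K_n/\mu^b)$.
It thus defines an $\oA$-linear map $\kappa_{n+1} : \overline\Omega^1 \to H^1(K_{n+1}/\mu^b)$.

\begin{dfn}
The \emph{Witt--Bockstein map} is $\kappa := \varinjlim \kappa_n : \overline\Omega^1 \to H^1(R/\mu^b)$.
\end{dfn}

Concretely, if $w \in W(R^0)$ lifts $x \in \oA$, then
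\begin{equation} \label{concrete}
\partial w \equiv py \bmod \pi^b \quad \text{for some } y \in W(R^1), \quad \text{and} \quad \kappa(\dd x) \text{ is the class of } y.
\end{equation}

Let $x_1, \ldots, x_d$ be as in lemma \ref{basis}.
Through $K_{n-1}$, they define coordinates of $\oA$.
By \eqref{carry} and \eqref{sizes}, the class $\kappa_n(\dd x_i)$ is represented by $\zeta_i := 1 \otimes \gamma(x_i) \in L_n^1$.
By lemmas \ref{basis} and \ref{free}, the products $\zeta_I := \zeta_{i_1} \cdots \zeta_{i_m}$ satisfy
\begin{equation} \label{zeta}
H^*(L_n/h) = \bigoplus\nolimits_I (\oA/h)\, \zeta_I \quad \text{whenever $h$ divides $f_n$.}
\end{equation}
This will tell us that $\kappa$ is bijective up to a factor $\mu$.

\begin{lem} \label{eta}
Let $N$ be a complex of torsion free $V$-modules, $f$ a divisor of $\mu$ and $z \in (\eta_fN)^1$ a cocycle of $\eta_fN/\mu^{1/p}$.
If $z \in \partial N^0 + \mu^bN^1$, then $z$ is a coboundary of $\eta_fN/\mu^{1/p}$.
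\end{lem}

\begin{proof}
Write $z = \partial y + \mu^{1/p}(\mu e)$.
Then $\partial y \in fN^1$, so that $y \in (\eta_fN)^0$.
Also, $\mu e \in fN^1$ and $\partial(\mu e) = \partial z/\mu^{1/p} \in f^2N^2$, so that $\mu e \in (\eta_fN)^1$.
\end{proof}

\begin{prop} \label{estim}
\begin{enumerate}
\item \label{eZ} If $x \in R^0$ and $\partial x \in \mu^{1+s}R^1$, then $x$ is congruent modulo $\mu^s$ to an element of $\oA$.
\item \label{eD} Any class in the image of $\kappa$ has a representative in $\mu^{1-s}R^1$.
\item \label{eS} The image of $\kappa$ contains $\mu H^1(R/\mu^b)$.
\item \label{eI} The kernel of $\kappa$ is contained in $\mu^{1/p}\overline\Omega^1$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $R/\mu^b = \varinjlim K_n/\mu^b$, we may in each case work in $K_n$ for some large $n$.
\begin{enumerate}
\item We have $\partial x \in \mu^sf_nK_n^1$, and $x$ therefore defines an element of $H^0(L_n/\mu^s) = \oA/\mu^s$.
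\item The class $\kappa_n(\sum a_i\dd x_i)$ is represented by $\sum a_i\zeta_i \in f_nK_n^1$.
\item Let $y \in K_n^1$ satisfy $\partial y \in \mu^bK_n^2$ and set $h := \mu^b/f_n$.
Then $f_ny \in L_n^1$ is a cocycle of $L_n/h$.
Since $v(h) \leq 1/p+s \leq v(f_n)$, we can use \eqref{zeta} to write
\[
f_ny = \sum a_i\zeta_i + \partial y' + he \quad \text{with } e \in L_n^1.
\]
As $he \in \mu^bK_n^1$, the class of $f_ny$ is $\kappa_n(\sum a_i\dd x_i)$.
It remains to multiply by $\mu/f_n$.
\item If $\kappa_n(\sum a_i\dd x_i) = 0$, then $\sum a_i\zeta_i$ vanishes in $H^1(L_n/\mu^{1/p})$ by lemma \ref{eta}.
By \eqref{zeta}, each $a_i$ is divisible by $\mu^{1/p}$. \qedhere
\end{enumerate}
\end{proof}

\section{Construction of the prism and of the lifting} \label{lift}

In this section, $\xi$ always denotes an element of $W(V)$ such that $\xi \equiv p \bmod \pi^b$.
We attach to it the cosimplicial ring
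\[
B = B_\xi := W(R)/\xi.
\]
For $a \leq b$, we have $(\xi, \pi^a) = (p, \pi^a)$ and therefore $B/\pi^a = R/\mu^a$.
The sequence $(\pi^b, p)$ is regular on $W(R^i)$, hence so is $(\pi^b, \xi)$, and it follows that $B^i$ has no $\pi$-torsion.
Being also derived $\pi$-complete, it is $\pi$-adically complete.

For $N \geq 0$ in $s\mathbb Z$, we set
\[
H_N := \{w \in B^0 : \partial w \in \pi^NB^1\}, \quad \mathrm{and} \quad H_\infty := H^0(B).
\]

\begin{dfn}
Let $N \in s\mathbb Z \cup \{\infty\}$ with $N \geq b+1$.
We say that $\xi$ has \emph{order} $N$ if, on every small open subset, every element of $\oA \subset B^0/\pi^b$ lifts to $H_N$.
\end{dfn}

By \eqref{sizes} and \eqref{goodrep}, the element $\xi = p$ has order $p-ps$.
We are looking for an element of infinite order.

\begin{lem} \label{approx}
If $\xi$ has order $N$, and $M \in s\mathbb Z$ satisfies $1 \leq M \leq N$, then
\[
H_M \subset H_N + \pi^{M-1}B^0.
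\]
\end{lem}

\begin{proof}
This is clear for $M = 1$.
If $M \geq 1+s$ and $w \in H_M$, then proposition \ref{estim}.\ref{eZ} allows us to write $w = w_0 + \pi^sw_1$ with $w_0 \in H_N$.
Since there is no $\pi$-torsion, we have $w_1 \in H_{M-s}$, and we conclude by induction.
\end{proof}

The next proposition is the main step.

\begin{prop} \label{step}
If $\xi$ has finite order $N$, then there exists $\lambda \in V$ such that
\[
\xi' := \xi + \pi^{N-1}[\lambda]
\]
has order $N+s$.
More precisely, if $w \in W(R^0)$ lifts an element of $\oA$ and $\partial w \in (\xi, \pi^N)$, then there exists $w' \equiv w \bmod \pi^{N-1}$ such that $\partial w' \in (\xi', \pi^{N+s})$.
\end{prop}

\begin{proof}
We first define the obstruction.
Given $x \in \oA$, we choose a lifting $w \in H_N$ and write $\partial w = \pi^Nz$ in $B^1$.
Then $z$ is a cocycle, and we let $o(x) \in H^1(R/\mu^b)$ be the class of $\pi z$.
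Let us check that it does not depend on $w$.
If $x = 0$, then $w \in \pi^bH_{N-b}$, and lemma \ref{approx} gives $w = \pi^bw_0 + \pi^{N-1}w_1$ with $w_0 \in H_N$.
It follows that $\pi z \equiv \partial w_1 \bmod \pi^b$, as required.

The map $o$ is a $V$-linear derivation, and it is compatible with restriction to smaller open subsets.
By proposition \ref{estim}.\ref{eS} and \ref{estim}.\ref{eI}, we have $o(x) = \kappa(\omega_x)$ for a form $\omega_x$ which is unique modulo $\mu^{1/p}$.
Thus $x \mapsto \omega_x$ is a derivation from $\cO_{\overline X}$ to $\overline\Omega^1/\mu^{1/p}$ defined on the whole of $\overline X$.
By lemma \ref{scalar}, there exists $\lambda \in V$ such that $\omega_x \equiv \lambda\,\dd x \bmod \mu^{1/p}$ for all $U$ and all $x$.
Since $1/p+1-s \geq 1+s$, proposition \ref{estim}.\ref{eD} shows that
\begin{equation} \label{obstr}
o(x) = \lambda\,\kappa(\dd x) \quad \text{in } H^1(R/\mu^{1+s}).
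\end{equation}

We now let $w \in W(R^0)$ be a lifting of $x$ with $\partial w = \xi y + \pi^Nz$.
By \eqref{concrete}, the class of $y$ is $\kappa(\dd x)$.
With $\xi'$ as in the statement, we have
\[
\partial w = \xi'y + \pi^{N-1}\bigl(\pi z - [\lambda]y\bigr).
\]
By \eqref{obstr}, there exists $w_1 \in W(R^0)$ such that $\pi z - [\lambda]y \equiv \partial w_1$ modulo $(p, \pi^{1+s})$.
Since $N-1 \geq b$, we have $\xi' \equiv p \bmod \pi^b$, and this ideal is equal to $(\xi', \pi^{1+s})$.
The element $w' := w - \pi^{N-1}w_1$ still lifts $x$ and has the required property.
\end{proof}

\begin{thm} \label{mainthm}
Let $X$ be simple and let $K$ be a deformation of its de Rham algebra with $r(K) < \infty$.
\begin{enumerate}
\item There exists an element $\xi$ of infinite order, and we may take $\xi \equiv p \bmod \pi^{p-1-ps}$.
\item For any $\xi$ of infinite order, $W(V)/\xi$ is the ring of integers $\cO_E$ of a perfectoid field $E$ of characteristic zero.
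The rings $A := H^0(W(R)/\xi)$ define a smooth proper formal $\cO_E$-scheme $\cX$ with special fiber $X$.
\item The ideal $(\xi)$ is unique.
\end{enumerate}
\end{thm}

\begin{proof}
\begin{enumerate}
\item
We start from $\xi = p$ and $N = p-ps$, and we apply proposition \ref{step} repeatedly.
The successive elements converge $\pi$-adically to some $\xi$.
For each $x \in \oA$, the successive liftings converge to a lifting $w \in W(R^0)$.
We have $\partial w \in (\xi, \pi^N)$ for all $N$, and therefore $\partial w = 0$ in $B^1_\xi$.

\item
Let us show that $p$ does not divide $\xi$.
Otherwise, $\xi/p$ is a unit and $B_\xi = R$.
Let $x \in \oA$ lift a coordinate $z$ of some non-empty $U$.
Then $x$ lifts to a cocycle of $R^0$.
For large $n$, it thus has a representative $x' \in K_n^0$ with $\partial x' \in \mu^{p+1}K_n^1$.
By \eqref{sizes}, we may assume that $f_{n+1}^pu^{1/p^n}$ divides $\mu^{p+1}$.
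By flatness of $V$ over $S$, we then have
\[
x' \in V \otimes_S \{y \in K^0 : \partial y \in u^{t_n+1}K^1\}.
\]
Reducing modulo $\mathfrak m$, we find that $z^{p^n}$ belongs to $Z_{t_n+1} = \cO_X^{p^{n+1}}$, which is absurd.

The image of $\xi$ in $W(k)$ is $p$.
Hence $\xi$ is primitive of degree one, and $W(V)/\xi$ is the ring of integers of an untilt $E$ of $V[1/u]$ (\cite{KL}, section 3.5).
Its characteristic is zero because $(\xi) \neq (p)$.

The ring $A$ is closed in $B^0$ and satisfies $A \cap \pi^aB^0 = \pi^aA$ for all $a$.
It is thus complete and torsion free, and $A/\pi^b$ is a subalgebra of $R^0/\mu^b$ containing $\oA$.
By proposition \ref{estim}.\ref{eZ}, we have $A/\pi^b = \oA + \pi^s(A/\pi^b)$, and it follows that $A/\pi^b = \oA$.
The rings $A$ therefore define a flat formal lifting $\cX$ of $\overline X$ over $\cO_E$.
It is smooth and proper because $\overline X$ is.

\item
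Let $\xi'$ also have infinite order, and let $\epsilon$ be its image in $\cO_E = W(V)/\xi$.
If $\epsilon = 0$, then $\xi'/\xi$ has image $1$ in $W(k)$ and is a unit.
Otherwise, we choose $\nu \geq b$ in $s\mathbb Z$ such that $\pi^\nu$ divides $\epsilon$ and $\epsilon$ divides $\pi^{\nu+s}$.
Let $x$ be a coordinate of $\oA$ and $w \in W(R^0)$ a lifting with $\partial w = \xi'y$.
The class of $y$ is $\kappa(\dd x)$.
By proposition \ref{estim}.\ref{eD}, we may modify $w$ by a multiple of $\xi'$ in such a way that $y \in (p, \pi^{1-s})$.
In $B_\xi$, we then have $\partial w = \epsilon y \in \pi^{\nu+1-s}B_\xi^1$, and lemma \ref{approx} gives $w \in A + \pi^{\nu-s}B_\xi^0$.
Hence $\epsilon y \in \pi^{\nu-s}\partial B_\xi^0$, so that $\pi^{2s}y$ is a coboundary.
This implies that $\kappa(\mu^{2s}\dd x) = 0$.
Since $2s < 1/p$, this contradicts proposition \ref{estim}.\ref{eI}. \qedhere
\end{enumerate}
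\end{proof}

\begin{rmk}
The pair $(E, \cX)$ does not depend on $s$ and $\mu$.
Indeed, given two choices with $\mu'$ dividing $\mu$, an element of infinite order for $\mu$ also has infinite order for $\mu'$, and uniqueness applies.
\end{rmk}

\section{Comparison with prismatic cohomology} \label{prism}

We assume in this section that frobenius is an isogeny on $K$.
By proposition \ref{rate}, theorem \ref{mainthm} applies, and we keep its notations, with $\xi \equiv p \bmod \pi^{p-1-ps}$.

If $u^{c_i}$ kills the $i$th cohomology module of the cone of $F$ on $U$, then $u^{c_i/p^{n+1}}$ kills that of the cone of $K_n \to K_{n+1}$.
Summing the geometric series, we see that
\begin{equation} \label{geom}
u^{c_i/p^n} \text{ kills } H^i\bigl(\mathrm{Cone}(K_n \to K_\infty)\bigr).
\end{equation}
This holds for all $n \geq 0$.
In particular, the cone of $K_0 \to K_\infty$ is derived complete, and
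\begin{equation} \label{generic}
\widehat K_0[1/u] \to R[1/u] \quad \text{is a quasi-isomorphism.}
\end{equation}

The pair $(W(V), (\xi))$ is a perfect prism, and $(W(R), (\xi))$, together with the map $A \to B$, is a cosimplicial object of the prismatic site of $A$ over it.
If $\Delta$ denotes the prismatic cohomology of $A$, we thus have a morphism of algebras $\Delta \to W(R)$.
It commutes with frobenius and is functorial in $U$.
We denote its reduction modulo $p$ by
\[
\rho : D := V \otimes^{\mathrm L}_{W(V)} \Delta \to R.
\]

\begin{prop} \label{local}
The map $\rho$ becomes a quasi-isomorphism when $u$ is inverted.
\end{prop}

\begin{proof}
We write $O(s)$ for a number bounded by $s$ times a constant that depends only on $d$.
We say that a map of complexes is \emph{nearly invertible} if, after derived reduction modulo $\mu^{1/p}$, its kernel and cokernel on $H^i$ are killed by $\mu^{O(s)}$ for all $i \leq d+2$.
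We set $f := \mu^{1-2s}$ and $M := \eta_fR$, and we compare two morphisms of algebras with values in $M$.

The first one is
\[
\iota : L_n \subset \eta_fK_n \to \eta_fK_\infty \to M.
\]
It is nearly invertible for large $n$.
Indeed, $L_n = \eta_{f_n/f}(\eta_fK_n)$ with $v(f_n/f) \leq 2s$, which deals with the inclusion.
For the middle map, we use \eqref{geom} and the first isomorphism in \eqref{decal}.
The last map is a quasi-isomorphism modulo $\mu^{1/p}$ because d\'ecalage commutes with completion (\cite{BMS}, lemma 6.20).

For the second one, set $g := \phi^{-1}(\xi) \cdots \phi^{-n}(\xi)$.
Iterating theorem 15.3 of \cite{BS}, we see that the $n$th power of frobenius factors through a morphism of algebras $\Delta \to \mathrm L\eta_g(\phi^{-n*}\Delta)$.
Since frobenius is bijective on $W(R)$, it follows that $\Delta \to W(R)$ factors multiplicatively through $\eta_gW(R)$.
The reduction of $\xi$ modulo $p$ has valuation at least $p-1-ps$.
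For large $n$, the reduction of $g$ is therefore divisible by $f$, and $\eta_gW(R)$ maps to $M$.
We obtain a morphism of algebras $\iota' : D \to M$ whose composite with $M \subset R$ is $\rho$.

By the Hodge--Tate comparison, we have $H^*(D/\mu^a) = \overline\Omega^*/\mu^a$ for $a \leq b$, and the class $\dd x$ is the reduction of the Bockstein, with respect to $\xi$, of a lifting of $x$ to $A$.
Thus, modulo $\mu^b$, the map $\rho$ induces the inclusion of $\oA$ in degree $0$ and, by \eqref{concrete}, it sends $\dd x$ to $\kappa(\dd x)$.
We claim that, with the notations of \eqref{zeta},
\[
\iota'(a\,\dd x_I) = \iota(a\,\zeta_I) \quad \text{in } H^*(M/\mu^{1/p}) \quad \text{for all } a \in \oA \text{ and all } I.
\]
By multiplicativity, it is enough to consider $a$ and the $\dd x_i$.
For $a$, the claim holds because $H^0(M/\mu^{1/p})$ injects into $R^0/\mu^{1/p}$.
The classes $\iota'(\dd x_i)$ and $\iota(\zeta_i)$ have representatives in $M^1$ whose images in $H^1(R/\mu^b)$ are both equal to $\kappa(\dd x_i)$, and we apply lemma \ref{eta} to their difference.

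It follows from the claim and \eqref{zeta} that $\iota'$ is nearly invertible too.
Let $Q$ be its cone, which is derived complete.
For $i \leq d+1$, the module $H^i(Q)/\mu^{1/p}$ injects into $H^i(Q/\mu^{1/p})$ and is killed by some $h = \mu^{O(s)}$.
We choose $s$ small enough that $v(h) < 1/p$.
Then the derived complete module $hH^i(Q)$ is equal to its product with $\mu^{1/p}/h \in \mathfrak m$, and it therefore vanishes.
Since $M[1/u] = R[1/u]$, this shows that $\rho[1/u]$ is bijective on $H^i$ for $i \leq d$.
In higher degrees, the cohomology of $D$ and of $\widehat K_0$ vanishes by completeness, and so does that of $R[1/u]$ by \eqref{generic}.
\end{proof}

We denote by $\RG(X,K)$ the $u$-adic completion of the alternating \v Cech complex of $K$ for a finite covering of $X$ by small open subsets.
Its reduction modulo $u$ has finite dimensional total cohomology, so that it is a perfect complex of $S$-modules.

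\begin{thm} \label{compar}
Let $X$ be simple and let $K$ be a deformation of its de Rham algebra on which frobenius is an isogeny.
Let $\cX/\cO_E$ be the associated lifting and $C$ a completed algebraic closure of $E$.
Then there are isomorphisms
\begin{align*}
\RG(X,K) \otimes_S V[1/u] &\simeq \RG_\Delta(\cX/W(V)) \otimes^{\mathrm L}_{W(V)} V[1/u], \\
\RG(X,K) \otimes_S C^\flat &\simeq \RG_{\mathrm{\acute et}}(\cX_C, \mathbb F_p) \otimes_{\mathbb F_p} C^\flat,
\end{align*}
which are compatible with frobenius.
\end{thm}

\begin{proof}
The maps $\widehat K_0 \to R \leftarrow D$ are functorial in $U$ and commute with frobenius.
The first isomorphism therefore follows from \eqref{generic} and proposition \ref{local} by taking \v Cech complexes.
The second one follows from the first by base change and the \'etale comparison for prismatic cohomology (\cite{BS}, theorem 1.8).
\end{proof}

\section{The lifting criterion} \label{crit}

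\begin{thm} \label{criterion}
If $X$ is simple, then the following are equivalent:
\begin{enumerate}
\item $X$ lifts to characteristic zero,
\item the de Rham algebra of $X$ has a deformation on which frobenius is an isogeny,
\item the de Rham algebra of $X$ has a deformation with finite ramification rate.
\end{enumerate}
\end{thm}

\begin{proof}
By propositions \ref{easy} and \ref{rate}, it only remains to show that the last condition implies the first.
Theorem \ref{mainthm} provides a lifting $\cX$ over $\cO_E$.
The ring $\cO_E/p^n$ is local with residue field $k$, and its maximal ideal is nil.
It is thus the filtered union of its artinian local $W(k)$-subalgebras, and $\cX/p^n$ descends to a deformation of $X$ over one of them.
The versal deformation ring $T$ of $X$ over $W(k)$ therefore maps to a ring in which $p^{n-1} \neq 0$.
Since $n$ is arbitrary, we have $T[1/p] \neq 0$.
As $T$ is a complete noetherian local ring with residue field $k$, a maximal ideal of $T[1/p]$ defines a local morphism from $T$ to the ring of integers of a finite extension of $W(k)[1/p]$.
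We pull back the versal deformation along this morphism.
\end{proof}

Curves are simple.
In higher dimension, the hypothesis can be removed as follows.
We denote by $X_\Sigma$ the blowing up of $X$ along a finite set $\Sigma$ of closed points.

\begin{cor} \label{general}
Let $X$ be any connected smooth proper $k$-scheme of dimension at least two.
There exists a finite set $\Sigma$ such that $X_\Sigma$ is simple.
For any such $\Sigma$, the scheme $X$ lifts to characteristic zero if and only if the de Rham algebra of $X_\Sigma$ has a deformation on which frobenius is an isogeny.
\end{cor}

\begin{proof}
Let $T_X$ be the tangent bundle.
An endomorphism of $T_X$ that is scalar on the fiber at every closed point is multiplication by a global function, that is, by a constant.
Since $\mathrm{End}(T_X)$ is finite dimensional, there exists a finite set $\Sigma$ such that any endomorphism that is scalar at the points of $\Sigma$ is a constant.

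Let $\sigma : X_\Sigma \to X$ be the blowing up and $\theta'$ an endomorphism of $T_{X_\Sigma}$.
Its restriction to $X \setminus \Sigma$ extends to an endomorphism $\theta$ of $T_X$, and the differential $T_{X_\Sigma} \to \sigma^*T_X$ intertwines $\theta'$ and $\sigma^*\theta$.
If $x \in \Sigma$ and $\ell$ is a line in the tangent space at $x$, then the image of this differential at the corresponding point of the exceptional divisor is $\ell$.
Hence $\theta$ preserves every line at $x$ and is scalar there.
It follows that $\theta$, and therefore $\theta'$, is a constant.

By theorem \ref{criterion}, it remains to recall that $X$ lifts if and only if $X_\Sigma$ does.
Given a lifting of $X$, we lift the points of $\Sigma$ to sections and blow them up.
Conversely, since $\mathrm R\sigma_*\cO_{X_\Sigma} = \cO_X$, the direct image of the structure sheaf of a lifting of $X_\Sigma$ is that of a lifting of $X$ (see \cite{CvS}, theorem 3.1).
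\end{proof}

\begin{rmks}
\begin{enumerate}
\item
Theorem \ref{criterion} also holds equivariantly: an action of a finite group on a simple $X$ lifts to characteristic zero if and only if there is an equivariant deformation of the de Rham algebra with finite ramification rate.
Indeed, the constructions of proposition \ref{easy} and theorem \ref{mainthm} are functorial for isomorphisms, and the equivariant deformation functor has a versal ring.
This applies in particular to the problem of lifting a curve together with a group of automorphisms.
\item
Some hypothesis such as simplicity is needed in section \ref{ramif}.
On a product of two curves, consider the tensor product of two deformations with different numbers $t_0$.
Its first non-zero Bockstein map is a partial differential, and proposition \ref{pages} fails.
\item
Our liftings are formal, and we make no assertion about their algebraization.
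We also leave open the case $p=2$.
Our approximation starts from liftings of order about $p$, whereas proposition \ref{step} requires an order greater than $2$.
\end{enumerate}
\end{rmks}

\end{document}
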